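# The number–area law for islands of fractional Brownian motion with multivariate time

Claude

*Autonomous unpublished manuscript*

*Abstract*. We count the islands, i.e. the connected components of the set above a level, of fractional Brownian motion of index $H\in(0,1)$ with $d$-dimensional time in a bounded domain. The main result: almost surely and uniformly in the level, the number of islands of volume greater than $a$ is $(\kappa L+o(1))a^{-(1-H/d)}$ as $a\to0$. Here $L$ is the local time, and $\kappa$ is given by an expected minimax of the field. This proves the Korčak–Mandelbrot law. Analogous laws hold for diameters and heights.

## 1. Introduction.

Let $w(t)$, $t\in R^d$, be fractional Brownian motion of index $H\in(0,1)$ (H-FBM), i.e. the continuous centered Gaussian field with $w(0)=0$ and $E(w(t)-w(t'))^2=|t-t'|^{2H}$. It is self-similar (ss) and has stationary increments (si):

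$$\{w(t_0+\lambda t)-w(t_0)\}\doteq\{\lambda^Hw(t)\},\qquad\lambda>0.\tag{1}$$

An *island* at level $u$ is a connected component $I$ of $\{w>u\}$. It has a volume $|I|$, a diameter, and a height $h(I)=\sup_Iw-u$. By the *size* $s(I)$ we mean any one of the three quantities

$$|I|^{1/d},\qquad\operatorname{diam}I,\qquad h(I)^{1/H}.\tag{2}$$

Fix a bounded convex domain $G$. Let $N_s(u,r)$ be the number of islands $I\subset G$ at level $u$ with $s(I)>r$.

Korčak (1938) observed that the areas of real islands follow a power law. Mandelbrot (1975) proposed H-FBM with $d=2$ as a model of relief. He predicted that the number of its islands of area greater than $a$ behaves like $a^{-(1-H/2)}$. The corresponding law for diameters is the hyperscaling hypothesis in the physical theory of contour lines (Isichenko, 1992; Kondev and Henley, 1995). These predictions rest on dimensional arguments, which do not exclude that a level carries a great many long thin islands. To our knowledge, neither law has been proved for H-FBM with $d\ge2$.

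The closest rigorous results are the following.

- For Brownian motion, Lévy's theorems recover the local time from the number of long or high excursions. They hold uniformly in the level (Perkins, 1981; Chacon et al, 1981).
- For $d=1$, Das et al (2023) extended the theorem on heights, i.e. on level crossings, to $H<1/2$. Mönch (2022) obtained a power law for excursion lengths under a Palm measure.
- For the Brownian sheet, Khoshnevisan (1995) found the order of the number of components higher than $h$.
- The law of large numbers of Nazarov and Sodin (2016) for nodal components concerns smooth fields.

We prove that, for all $d\ge1$, all $H\in(0,1)$ and each of the sizes (2), almost surely

$$\sup_u\left|r^{d-H}N_s(u,r)-\kappa_sL(u)\right|=O(r^\delta),\qquad r\to0.\tag{3}$$

Here $L$ is the local time of $w$ in $G$, i.e. the continuous density of its occupation measure (Pitt, 1978). The constants $\kappa_s\in(0,\infty)$ and $\delta>0$ are non-random and do not depend on $G$. For $s=|I|^{1/d}$,

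$$\kappa_s=\frac{H}{d-H}\,E\inf_A\sup_{t\in A}w(t),\tag{4}$$

where $A$ runs over connected open sets with $0\in A$ and $|A|>1$.

Our starting point is the approach of Molchan (2016) to survival exponents, which develops that of Aurzada et al (2018). There, the si-property turns a probability into a mean number of records per unit volume. The record increments add up to an extremum, whose mean is known from the ss-property. A function from the reproducing kernel space is then used to move the level.

We follow the record lows of $w$ along the island of 0 as the sea recedes. This gives the exact power law and the constant (4) on average over the levels (Section 3). Shifts from the reproducing kernel space exclude thin islands, first at one level and then at all levels at once (Section 2). The first of these steps also borrows a device of Aizenman et al (1987) from percolation theory: the number of pivotal sites is compared with a centered sum over the cluster. In Section 4 we remove the average over the levels.

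Positive constants $c,C$ depend only on $d,H,G$ and may change from line to line. Suprema of Gaussian fields are estimated by the standard Dudley and Borell inequalities (Adler and Taylor, 2007).

## 2. Thin islands.

Put $D_R=(-R,R)^d$. Let $I_u(x)$ be the island at level $u$ that contains $x$, and let $I_u(x,R)$ be the component of $x$ in $\{w>u\}\cap(x+D_R)$. Both are empty if $w(x)\le u$.

Denote by $T(x,R,h)$ the set of levels $u$ such that

- the closure of $I_u(x,R)$ meets the boundary of $x+D_R$, and
- $w\le u+h$ on $I_u(x,R)$.

This is an interval, possibly empty, contained in $[w(x)-h,w(x))$. It decreases as $R$ grows.

**Proposition 1.** The length of this interval satisfies

$$E|T(x,R,h)|\le Ch\exp\big(-c(Rh^{-1/H})^{1/2}\big).\tag{5}$$

**Proof.** By (1), it suffices to show that $P(u\in T(0,K,1))\le Ce^{-c\sqrt K}$ for large $K$, uniformly in $u<0$.

Fix a smooth $\varphi$ with $0\le\varphi\le1$ and support in $D_1$, equal to 1 on $Q=[-1/2,1/2]^d$. Put $\varphi_z=\varphi(\cdot-z)$, $z\in Z^d$. By the Appendix,

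$$w=w'+\sigma\sum_{0<|z|_\infty\le K}\zeta_z\varphi_z,\tag{6}$$

where $\sigma>0$ does not depend on $K$, and the $\zeta_z$ are independent standard normal variables, independent of $w'$.

For an integer $R\ge1$, the event $\{u\in T(0,R,1)\}$ belongs to the $\sigma$-algebra $\mathcal F_R$ generated by $w'$ and the $\zeta_z$ with $|z|_\infty\le R$. Put $W=\lceil\sqrt K\rceil$. We shall prove that, for integers $R\ge0$ with $R'=R+2W\le K$,

$$P(u\in T(0,R',1)\mid\mathcal F_R)\le C/W.\tag{7}$$

The right side is less than $1/2$ for large $K$. Applying (7) $\lfloor K/(2W)\rfloor$ times then gives the result.

From now on we condition on $\mathcal F_R$. Call $z$ *free* if $R<|z|_\infty\le R'$. Put $I=I_u(0,R')$ and $A=\{w\le u+1\text{ on }I\}$. Define

$$S=\{z\text{ free}:\operatorname{supp}\varphi_z\cap\bar I\ne\emptyset\},\qquad S_0=\{z\text{ free}:(z+Q)\cap I\ne\emptyset\}.$$

A change of the free variables outside $S$ does not affect $w$ on $\bar I$. Hence it does not affect $I$, $S$ or $1_A$. In particular, the event $A\cap\{z\notin S\}$ does not depend on $\zeta_z$, and the event $\{S=B\}$ depends only on $\zeta_z$, $z\in B$.

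The event $A$ is decreasing in each $\zeta_z$. If $A$ occurs and $z\in S_0$, then adding $1/\sigma$ to $\zeta_z$ raises $w$ by 1 at a point of $I$, and so destroys $A$. The Gaussian shift formula gives

$$P(A,\ z\in S_0)\le E[1_AY_z]=E[1_AY_z1_{z\in S}],\qquad Y_z=1-e^{\zeta_z/\sigma-1/(2\sigma^2)}.\tag{8}$$

The equality holds because $EY_z=0$.

Introduce the weights $g_z=\min(1,e^{|z|_\infty-R-W})$ and put $V=\sum_{S_0}g_z$. If $z\in S$, then $z'+Q$ meets $I$ for some $z'$ with $|z-z'|_\infty\le1$. Either $z'\in S_0$, or $|z|_\infty=R+1$. Therefore, with $C_0=3^de$ and $K$ large,

$$\sum_Sg_z\le C_0V+(2K+1)^de^{1-W}\le C_0V+1.$$

Put $Y'_z=Y_z-1/(2C_0)$ and $\Sigma=\sum_Sg_zY'_z$. Multiplying (8) by $g_z$ and summing, we get

$$E[1_AV]\le\tfrac12E[1_AV]+1+E\Sigma^+.\tag{9}$$

The variable $Y'_z$ is bounded above and has negative mean. Hence $Ee^{\lambda Y'_z}\le1$ for some constant $\lambda>0$. By Jensen's inequality, also $Ee^{\lambda g_zY'_z}\le1$. Let $\tilde P$ be the product law in which each free $\zeta_z$ is tilted by the normalized factor $e^{\lambda g_zY'_z}$. Since $\{S=B\}$ depends only on the variables in $B$,

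$$Ee^{\lambda\Sigma}=\sum_BE\Big[1_{S=B}\prod_{z\in B}e^{\lambda g_zY'_z}\Big]\le\sum_B\tilde P(S=B)=1.$$

Thus $E\Sigma^+\le1/\lambda$, and (9) gives $E[1_AV]\le C$.

If $\bar I$ meets $\partial D_{R'}$, then $S_0$ contains a site with $|z|_\infty=j$ for every integer $j\in(R+W,R']$. In that case $V\ge W$, so Markov's inequality proves (7). ∎

An interval of small mean length could still be non-empty with high probability. The next statement rules this out.

**Proposition 2.** For $K\ge1$,

$$P(T(0,K,1)\ne\emptyset)\le Ce^{-c\sqrt K}.\tag{10}$$

**Proof.** Let $K$ be large. For a continuous function $f$, let $U(f)$ be the least $u$ such that $f\le u+1$ on the component of 0 in $\{f>u\}\cap D_K$. The least value exists, because the component at level $u$ is the union of the components at levels $u'>u$. The functional $U$ is non-decreasing, and $U(f+v)=U(f)+v$ for constants $v$. If $T(0,K,1)$ is non-empty, it contains $U(w)$.

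Put $\delta_j=(K^34^j)^{-2/H}$ and

$$T_{in}=T(0,K/8,1),\qquad T_{out}=\bigcup_{j\ge0}\ \bigcup_{\substack{y\in\delta_jZ^d\\K/2\le|y|_\infty\le K}}T(y,K2^{-j-6},4^{-j}).$$

By (5),

$$E|T_{in}|+E|T_{out}|\le Ce^{-c\sqrt K}+C\sum_{j\ge0}(K4^j)^Ce^{-c\sqrt{K2^j}}\le Ce^{-c'\sqrt K}.\tag{11}$$

Outside an event of probability at most $Ce^{-cK}$,

$$|w(t)-w(t')|\le K^2|t-t'|_\infty^{H/2},\qquad t,t'\in D_K.\tag{12}$$

We claim that (12) implies $T(0,K,1)\subset T_{in}\cap T_{out}$. Only the inclusion in $T_{out}$ needs proof.

Let $u\in T(0,K,1)$. Choose $x\in I_u(0,K)$ with $|x|_\infty=3K/4$. Put $R_j=(1+2^{-j})K/16$, and let $h_j$ be the supremum of $w-u$ over $I_u(x,R_j)$. We have $h_0\le1$ and $h_j\ge w(x)-u>0$ for all $j$. Hence there is $j\ge0$ with

$$h_j\le4^{-j},\qquad h_{j+1}>4^{-j-1}.$$

Take $x'\in I_u(x,R_{j+1})$ with $w(x')>u+4^{-j-1}$, and take $y\in\delta_jZ^d$ with $|y-x'|_\infty\le\delta_j$. By (12), $w>u$ on the segment $[x',y]$. Since $R_j-R_{j+1}=K2^{-j-5}$, it follows that

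$$I_u(y,K2^{-j-6})\subset I_u(x,R_j).$$

So $w\le u+4^{-j}$ on the left-hand set. Its closure meets the boundary of its cube, because $y$ is joined to 0 within $\{w>u\}$. This proves the claim.

It remains to estimate $P(U(w)\in T_{in}\cap T_{out})$. Fix a smooth compactly supported $\psi$ with $0\le\psi\le1$, equal to 0 on $D_{1/8}$ and to 1 on $\{1/4\le|t|_\infty\le2\}$. Put $\psi_K=\psi(\cdot/K)$. By the Appendix,

$$w=w^\circ+\xi\psi_K,\tag{13}$$

where $\xi$ is independent of $w^\circ$ and has density at most $C$. Let $T^\circ_{in}$ and $T^\circ_{out}$ be the sets constructed from $w^\circ$. Then $T_{in}=T^\circ_{in}$ and $T_{out}=T^\circ_{out}+\xi$.

Fix $w^\circ$ and put $q(v)=U(w^\circ+v\psi_K)$. Both $q(v)$ and $v-q(v)$ are non-decreasing, hence 1-Lipschitz. Our event is $\{\xi\in J\}$, where

$$J=\{v:\ q(v)\in T^\circ_{in},\ \ q(v)-v\in T^\circ_{out}\}.$$

By a change of variables in each integral,

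$$|J|=\int_Jq'(v)\,dv+\int_J(1-q'(v))\,dv\le|T^\circ_{in}|+|T^\circ_{out}|.$$

So the probability of the event is at most $CE(|T_{in}|+|T_{out}|)$. Now (10) follows from (11). ∎

Let $s_*(I)$ and $s^*(I)$ be the least and the greatest of the three sizes (2). Put

$$\Theta_r(t)=\sup\{s^*(I_u(t)):\ u<w(t),\ s_*(I_u(t))\le r\},\qquad\sup\emptyset=0.$$

**Proposition 3.** For all $t$, all $r>0$ and $K\ge1$,

$$P(\Theta_r(t)>Kr)\le C\exp(-K^c).\tag{14}$$

Moreover, almost surely there is $r_0>0$ such that every island $I\subset G$, at any level, with $s_*(I)\le r_0$ satisfies

$$s^*(I)\le s_*(I)\big(\ln(1/s_*(I))\big)^C.\tag{15}$$

***Consequence***. In every dimension, small islands satisfy $|I|=(\operatorname{diam}I)^{d+o(1)}$ and $h(I)=(\operatorname{diam}I)^{H+o(1)}$, uniformly over all islands in $G$ and all levels.

**Proof.** By (1), take $t=0$ and $r=1$, and let $K$ be large. Put $K'=K/(2\sqrt d)$ and $M=K^{H/2}$. Outside an event of probability at most $C\exp(-K^c)$, the following hold:

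- $|w(t)-w(t')|<M$ whenever $t\in D_{K'}$ and $|t-t'|_\infty\le1$;
- $T(0,K',M)=\emptyset$, by (10) and (1).

Suppose $s_*(I_u(0))\le1$. Since $|I|\le(\operatorname{diam}I)^d$, either the height or the volume of $I_u(0)$ is at most 1. In both cases $w\le u+M$ on $I_u(0,K')$: a higher point would be the center of a cube of side 2 contained in the island. As $u\notin T(0,K',M)$, the island does not leave $D_{K'}$. All its sizes are then at most $K$. This proves (14).

By (14) and the Borel–Cantelli lemma, $\Theta_r(t)\le r(\ln1/r)^C$ for all small dyadic $r$ and all $t\in r^3Z^d\cap G$. An island $I\subset G$ with $r/2<s_*(I)\le r$ has height greater than $(r/2)^H$. Since $w$ is locally Hölder of order $H/2$, such an island contains a point of $r^3Z^d$ when $r$ is small. This gives (15). ∎

## 3. The mean count.

For a property $B$ of an island, define

$$\nu(B)=E\int_{-\infty}^01_B(I_u(0))\,du,\qquad n(B)=E\int_{-\infty}^0\frac{1_B(I_u(0))}{|I_u(0)|}\,du,$$

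where $1/\infty=0$. If $B$ is translation invariant, Fubini's theorem and the si-property give

$$E\int_R\ \sum_{I\text{ at level }u}1_B(I)\frac{|I\cap G|}{|I|}\,du=|G|\,n(B).$$

Thus $n(B)$ is the mean number of islands with property $B$ per unit volume, integrated over the levels.

**Proposition 4.** For each of the sizes (2) there is $\kappa_s\in(0,\infty)$ such that

$$n(s>r)=\kappa_sr^{H-d},\qquad r>0.\tag{16}$$

For $s=|I|^{1/d}$ the constant is given by (4). In addition, for $K\ge1$,

$$n(1<s\le2;\ \ s_*\le1/K\text{ or }s^*\ge K)\le C\exp(-K^c).\tag{17}$$

***Remark***. For $d=1$ the constant (4) equals $H\,E\max_{[0,1]}w$. At $H=1/2$ this is Lévy's value $1/\sqrt{2\pi}$.

**Proof.** Write $\Theta_r=\Theta_r(0)$, and let $B_K$ be the property in (17). If $s(I_u(0))\le2$, then $-u\le h(I_u(0))\le\Theta_2^H$. By (14) and the Cauchy–Schwarz inequality,

$$\nu(B_K)\le E[\Theta_2^H;\ \Theta_{1/K}>1\text{ or }\Theta_2\ge K]\le C\exp(-K^c).$$

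Splitting according to the dyadic order of $|I|^{1/d}$, we get

$$n(B_K)\le K^d\nu(B_K)+\sum_{j\ge0}(2^{j+1}K)^d\nu(B_{2^jK}).$$

This proves (17). The case $K=1$ shows that $n(1<s\le2)<\infty$.

By the ss-property, multiplying all thresholds for $s$ by $r$ multiplies $n$ by $r^{H-d}$. By (14), an island $I_u(0)$ with $s=\infty$ has infinite volume, so $n(s=\infty)=0$. Summing over dyadic intervals gives (16) with $\kappa_s<\infty$.

By a Cameron–Martin shift, $w<-1$ on the unit sphere with positive probability. On this event $I_u(0)$ is bounded for all $u\in(-1,0)$. Hence $n\ne0$ and $\kappa_s>0$.

To find the constant, lower the level from $u=0$. The island $I_u(0)$ grows, and its volume stays at most $a$ down to the record depth

$$m(a)=\inf\Big\{\sup_A(-w):\ A\text{ connected and open},\ 0\in A,\ |A|>a\Big\}.$$

Indeed, if $|I_u(0)|>a$, then $A=I_u(0)$ shows that $m(a)\le-u$. Conversely, if $m(a)<-u$, then some such $A$ lies in $I_u(0)$. Therefore

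$$\nu(|I|\le a)=Em(a)=a^{H/d}Em(1).\tag{18}$$

It follows that

$$n(|I|>1)=Em(1)\int_1^\infty a^{-1}\,d(a^{H/d})=\frac{H}{d-H}Em(1).$$

This is (4), because $-w\doteq w$.

Finally, let $d=1$. All islands are then bounded intervals. By Fubini's theorem and the si-property, $\nu$ is unchanged when the origin is moved to a uniformly chosen point of its island. Hence

$$E\max_{[0,1]}(-w)=\nu(\sup I\le1)=\int\min(|I|,1)\,dn=\int_0^1\kappa_sr^{H-1}dr=\kappa_s/H,$$

which proves the Remark. ∎

## 4. The count at a given level.

Let $r$ be small and put $K=r^{-\varepsilon}$. We say that an event is *overwhelming* if its complement has probability $O(r^k)$ for every $k$. Constants may now also depend on $\varepsilon$ and $k$.

Call a Borel functional $\Phi:C(\bar D_K)\to[0,K^d]$ *admissible* if it is non-increasing and $\Phi(f)=0$ whenever $\min f>1$. Put

$$S_\Phi(u)=r^{-H}\int_G1_{w(t)>u}\,\Phi\big(r^{-H}(w(t+r\,\cdot)-u)\big)\,dt,\qquad\bar\Phi=E\int_0^\infty\Phi(w+v)\,dv.$$

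Note that $\bar\Phi\le K^dE(1+\sup_{D_K}|w|)\le CK^{d+1}$. For $\Phi(f)=1_{f(0)\le1}$ we have $\bar\Phi=1$, and $S_\Phi(u)$ equals

$$L_r(u)=r^{-H}|\{t\in G:\ u<w(t)\le u+r^H\}|.$$

**Proposition 5.** For every sufficiently small $\varepsilon>0$ there is $\delta>0$ such that, for each admissible $\Phi$, the event

$$|S_\Phi(u)-\bar\Phi L_r(u)|\le r^\delta(1+L_r(u))\quad\text{for all }u\in R\tag{19}$$

is overwhelming. The probability bounds are uniform in $\Phi$.

**Proof.** Put

$$\gamma=\frac{1-H}{4d},\qquad a=r^{1-\gamma},\qquad b=r^{1-2\gamma},\qquad\eta=r^{\gamma(1-H)/2},$$

and take $\varepsilon<\gamma(1-H)/2$. We write $\rho$ for any quantity of the form $CK^Cr^c$ whose exponents do not depend on $\varepsilon$. For small $\varepsilon$, it is bounded by a positive power of $r$.

Statement (19) is unaffected by adding a random constant to $w$. By the Appendix, we may therefore replace $w$ by a sum $X+Y+Z$ of independent centered Gaussian fields with the following properties.

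- $X$ and $Y$ are stationary and have range of dependence at most $b$.
- $\operatorname{Var}X(t)\asymp a^{2H}$ and $\operatorname{Var}Y(t)\asymp b^{2H}$.
- The increments of $X$ have variance at most $|t-t'|^{2H}$. Those of $Y+Z$ have variance at most $Ca^{2H-2}|t-t'|^2$.

*Freezing the large scales.* Over distances of order $Kr$, the increments of $Y+Z$ have standard deviation at most $CKr^H\eta^2$. Hence the event

$$|(Y+Z)(t+rx)-(Y+Z)(t)|\le\eta r^H,\qquad t\in G,\ x\in D_K,\tag{20}$$

is overwhelming. On another overwhelming event, $S_\Phi(u)=L_r(u)=0$ for all $|u|>1/r$.

For $u'\in\eta r^HZ$ with $|u'|\le2/r$, define

$$f_t=r^{-H}\big(X(t+r\,\cdot)+Y(t)+Z(t)-u'\big),$$

$$F^\pm(f)=1_{f(0)>\mp\eta}\,\Phi(f\mp2\eta),\qquad S^\pm(u')=r^{-H}\int_GF^\pm(f_t)\,dt.$$

By (20) and the monotonicity of $\Phi$,

$$S^-(u')\le S_\Phi(u)\le S^+(u')\quad\text{if }|u-u'|\le\eta r^H.\tag{21}$$

*The conditional mean.* Fix $t$ and put $\chi=r^{-H}(X(t+r\,\cdot)-X(t))$. Let $p$ be the density of $Y(t)$. Integrating over $Y(t)$ first, we get

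$$r^{-H}E[F^\pm(f_t)\mid Z]=E_X\int_RF^\pm(\chi+v)\,p\big(u'-Z(t)+r^Hv-X(t)\big)\,dv.\tag{22}$$

The integrand vanishes unless $|v|\le2+\|\chi\|_\infty$. For such $v$, we have $|r^Hv-X(t)|\le Ka^H$ on an overwhelming event that depends only on $X$. Its complement contributes $O(r^k)$ to (22) for every $k$.

For $|x|\le Ka^H$ and all $y$,

$$p(y+x)=p(y)\big(1+O(K^2r^{\gamma H})\big)+O(r^k).$$

Indeed, for $|y|\le Kb^H$ one compares the two Gaussian exponents. For larger $|y|$ both densities are $O(r^k)$.

Next, monotonicity and the bound $\Phi\le K^d$ show that the functional $f\mapsto\int_0^\infty\Phi(f+v)\,dv$ is $K^d$-Lipschitz in the uniform norm. The field $\chi$ differs from the H-FBM $r^{-H}(w(t+r\,\cdot)-w(t))$ by a term whose uniform norm has mean at most $\eta$. Thus

$$E\int_RF^\pm(\chi+v)\,dv=E\int_0^\infty\Phi(\chi+v\mp3\eta)\,dv=\bar\Phi+O(K^d\eta).$$

Substituting into (22) and integrating over $G$, we obtain

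$$\big|E[S^\pm(u')\mid Z]-\bar\Phi\Lambda(u')\big|\le\rho(1+\Lambda(u')),\qquad\Lambda(u')=\int_Gp(u'-Z(t))\,dt.\tag{23}$$

The function $\Lambda$ does not depend on $\Phi$.

*Concentration.* Cut $G$ by a grid of cubes of side $b$. Each cube contributes to $S^\pm(u')$ a number in $[0,\beta]$, where

$$\beta=r^{-H}K^db^d\le K^dr^{(1-H)/2}.$$

Since $Kr=o(b)$, these contributions split into $3^d$ families, each consisting of variables that are independent given $Z$.

Suppose a sum of independent variables with values in $[0,\beta]$ has mean $m$, and $K\sqrt\beta\le1$. By Bernstein's inequality, it deviates from $m$ by more than $K\sqrt\beta(1+m)$ with probability at most $2e^{-K^2/4}$. There are only polynomially many levels $u'$. Together with (21) and (23), this shows that on an overwhelming event

$$|S_\Phi(u)-\bar\Phi\Lambda(u')|\le\rho(1+\Lambda(u'))\quad\text{whenever }|u-u'|\le\eta r^H.$$

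The same estimate for $\Phi(f)=1_{f(0)\le1}$ reads $|L_r(u)-\Lambda(u')|\le\rho(1+\Lambda(u'))$. Eliminate $\Lambda(u')$, using $\bar\Phi\le CK^{d+1}$. For small $\varepsilon$ this gives (19). ∎

**Proposition 6.** Let $d\ge1$ and $H\in(0,1)$. For each of the sizes (2), relation (3) holds almost surely, with the constant $\kappa_s$ of Proposition 4.

***Consequence 1***. Almost surely, at every level with $L(u)>0$, the number of islands in $G$ of volume greater than $a$ is asymptotic to $\kappa_sL(u)a^{-(1-H/d)}$ as $a\to0$, with $\kappa_s$ from (4). For $d=2$ this is Mandelbrot's number–area law.

***Consequence 2***. For $d=1$, Lévy's theorems on long excursions and on level crossings hold for every $H\in(0,1)$, uniformly in the level. In particular, the number of excursions above $u$ of height greater than $h$, multiplied by $h^{1/H-1}$, converges to a positive constant times $L(u)$ as $h\to0$.

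**Proof.** Let $r$ run over the numbers $2^{-j}$. By the Borel–Cantelli lemma, we may apply (19) to polynomially many functionals for each small $r$. Below, the constants in $O(\cdot)$ may be random, but they do not depend on $u$.

First take $\Phi(f)=1_{f(0)\le2^{-H}}$. Then $S_\Phi=2^{-H}L_{r/2}$ and $\bar\Phi=2^{-H}$, so

$$|L_{r/2}-L_r|\le2r^\delta(1+L_r).$$

Hence the functions $L_r$ are uniformly bounded and converge uniformly. Each $L_r$ is the occupation measure smoothed over an interval of length $r^H$, so the limit is a density of this measure. The $L_r$ are then continuous, and so is their limit. Thus

$$\sup_u|L_r(u)-L(u)|=O(r^\delta).\tag{24}$$

For $f\in C(\bar D_K)$, let $I(f)$ be the component of 0 in $\{f>0\}\cap D_K$. Its height is $\sup_{I(f)}f$. For $\theta\in[1,2]$ put

$$\Phi_\theta(f)=\min(K^d,|I(f)|^{-1})\,1\{\operatorname{diam}I(f)<K,\ s(I(f))\le\theta\},$$

with $\Phi_\theta(f)=K^d$ if $I(f)$ is empty. The three sizes are non-decreasing and lower semicontinuous in $f$, so $\Phi_\theta$ is admissible. A component with $\operatorname{diam}I(f)<K$ stays away from $\partial D_K$, so it is a whole island. By (16) and (17),

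$$\bar\Phi_2-\bar\Phi_\theta=\kappa_s(\theta^{H-d}-2^{H-d})+O(\exp(-K^c)).\tag{25}$$

Consider an island $I\subset G$ with $\theta r<s(I)\le2r$. By (15), all its sizes lie in $(r/K,Kr)$ when $r$ is small. So it contributes exactly 1 to $r^{H-d}(S_{\Phi_2}-S_{\Phi_\theta})$. All other contributions come from points within distance $Kr$ of $\partial G$, and these points have total volume $O(Kr)$. Therefore

$$r^{d-H}\big(N_s(u,\theta r)-N_s(u,2r)\big)=S_{\Phi_2}(u)-S_{\Phi_\theta}(u)+O(K^{d+1}r^{1-H}).$$

Take $\varepsilon<(1-H)/(2d+2)$, and decrease $\delta$ so that $\delta<(1-H)/2$. By (19), (24) and (25),

$$N_s(u,\theta r)-N_s(u,2r)=\kappa_sL(u)\big((\theta r)^{H-d}-(2r)^{H-d}\big)+O(r^{H-d+\delta})\tag{26}$$

for all $\theta\in[1,2]\cap rZ$. By monotonicity in $\theta$, (26) extends to all $\theta\in[1,2]$.

Fix a dyadic $r_1$ below which (26) holds. By (15), the volumes of the islands $I\subset G$ with $s(I)>r_1$ are bounded below, uniformly in the level. Hence $\sup_uN_s(u,r_1)<\infty$.

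Now sum (26) over the dyadic scales up to $r_1$. The main terms telescope. Since $\delta<d-H$, the errors form a geometric series of order $r^{H-d+\delta}$. This proves (3). ∎

## Appendix

***The decompositions (6) and (13).*** A smooth compactly supported $f$ with $f(0)=0$ belongs to the reproducing kernel space of H-FBM, and

$$\|f\|_H^2=c\int|\hat f(\lambda)|^2|\lambda|^{d+2H}d\lambda$$

(Molchan, 1999, 2016). To such an $f$ corresponds a Gaussian variable $\eta_f$, linear in $w$, with $E\eta_fw(t)=f(t)$ and $E\eta_f\eta_g=\langle f,g\rangle_H$.

For (13), take $\xi=\eta_{\psi_K}/\|\psi_K\|_H^2$. Then $w-\xi\psi_K$ is independent of $\xi$. The density of $\xi$ is at most $\|\psi_K\|_H=K^{-H}\|\psi\|_H$.

For (6), note that $\|\cdot\|_H$ is dominated by the $L^2$ Sobolev norm of order $d+1$. The supports of the $\varphi_z$ have bounded overlap. Hence, for some constant $\sigma>0$,

$$\Big\|\sum_{z\ne0}a_z\varphi_z\Big\|_H^2\le\sigma^{-2}\sum_{z\ne0}a_z^2.$$

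So the Gram matrix $\Gamma$ of the functions in (6) satisfies $\sigma^2\Gamma\le\mathrm{Id}$. Put $\zeta_z=\sigma\eta_{\varphi_z}+\zeta'_z$, where $\zeta'$ is an independent centered Gaussian vector with covariance $\mathrm{Id}-\sigma^2\Gamma$. The $\zeta_z$ are independent standard normal variables, and $E\zeta_zw(t)=\sigma\varphi_z(t)$. Therefore $w'=w-\sigma\sum\zeta_z\varphi_z$ is independent of them.

***The fields $X,Y,Z$ of Proposition 5.*** Let $g\ne0$ be a smooth radial function supported in $\{|t|<1/2\}$. Let $\mathcal W$ be white noise on $R^d\times(0,\infty)$. The field

$$\iint\Big[g\Big(\frac{t-x}{l}\Big)-g\Big(\frac{-x}{l}\Big)\Big]\,l^{H-(d+1)/2}\,\mathcal W(dx,dl)$$

vanishes at 0. Its increments have variance

$$\int_0^\infty l^{2H-1}\,\big\|g(\cdot+(t-t')/l)-g\big\|_{L^2}^2\,dl=c|t-t'|^{2H}.$$

The integral converges because the squared norm is at most $C\min(1,|t-t'|^2/l^2)$. After normalizing $g$, this field is H-FBM.

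Let $Z$ be the part of the stochastic integral over $l>b$. Let $X$ and $Y$ be the parts over $l<a$ and $a<l<b$, taken without the term $g(-x/l)$. Then

$$w=X+Y+Z-X(0)-Y(0).$$

The three fields are independent, and $X,Y$ are stationary with range of dependence at most $b$. Moreover, $\operatorname{Var}X(t)=ca^{2H}$ and $\operatorname{Var}Y(t)=c(b^{2H}-a^{2H})$. The bounds on the increments follow by restricting the variance integral to $l<a$ and to $l>a$.

## References

Adler, R., Taylor, J. (2007). *Random Fields and Geometry*. Springer.

Aizenman, M., Kesten, H., Newman, C. (1987). Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* 111.

Aurzada, F., Guillotin-Plantard, N., Pène, F. (2018). Persistence probabilities for stationary increment processes. *Stochastic Process. Appl.* 128.

Chacon, R., Le Jan, Y., Perkins, E., Taylor, S. J. (1981). Generalised arc length for Brownian motion and Lévy processes. *Z. Wahrsch. Verw. Gebiete* 57.

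Das, P., Łochowski, R., Matsuda, T., Perkowski, N. (2023). Level crossings of fractional Brownian motion. arXiv preprint.

Isichenko, M. (1992). Percolation, statistical topography, and transport in random media. *Rev. Mod. Phys.* 64.

Khoshnevisan, D. (1995). On the distribution of bubbles of the Brownian sheet. *Ann. Probab.* 23.

Kondev, J., Henley, C. (1995). Geometrical exponents of contour loops on random Gaussian surfaces. *Phys. Rev. Lett.* 74.

Korčak, J. (1938). Deux types fondamentaux de distribution statistique. *Bull. Inst. Internat. Statist.*

Mandelbrot, B. (1975). Stochastic models for the Earth's relief, the shape and the fractal dimension of the coastlines, and the number-area rule for islands. *Proc. Natl. Acad. Sci. USA* 72.

Molchan, G. (1999). Maximum of a fractional Brownian motion: probabilities of small values. *Comm. Math. Phys.* 205.

Molchan, G. (2016). Survival exponents for fractional Brownian motion with multivariate time. arXiv preprint.

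Mönch, C. (2022). Universality for persistence exponents of local times of self-similar processes with stationary increments. *J. Theoret. Probab.* 35.

Nazarov, F., Sodin, M. (2016). Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions. *J. Math. Phys. Anal. Geom.* 12.

Perkins, E. (1981). A global intrinsic characterization of Brownian local time. *Ann. Probab.* 9.

Pitt, L. (1978). Local times for Gaussian vector fields. *Indiana Univ. Math. J.* 27.
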